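\documentclass[twoside,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\s}{\sigma}
\newcommand{\Sig}{\Sigma}
\newcommand{\ov}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title{\bf On harmonic maps of prescribed degree\\
from hyperelliptic surfaces to the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
\begin{abstract}
\noindent
We adapt the many-bubble argument of Bahri and Coron to harmonic maps. We prove
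that every continuous map from a closed Riemann surface of genus two to the round
sphere is homotopic to a harmonic map, whatever the conformal structure. On
hyperelliptic surfaces of genus $g$, we decide the existence of a harmonic map of
degree $d$ for all but finitely many pairs $(g,d)$.

\bigskip
\noindent 2020 Mathematics Subject Classification: 58E20, 53C43, 30F30
\end{abstract}
}

\section{Introduction}
Given a closed Riemann surface $\Sig$ of genus $g$ and an integer $d$, consider
the problem
$$
\left\{
\begin{array}{ll}
-\Delta u=|\nabla u|^2u&\mbox{ on }\ \Sig,\\[1mm]
u:\Sig\to S^2\subset\R^3&\mbox{ smooth},\\[1mm]
\deg u=d.&
\end{array}
\right.\leqno (P)
$$
Its solutions are the harmonic maps in a given homotopy class. When the target has
trivial second homotopy group, each class of maps from $\Sig$ contains a map of
least energy (Lemaire \cite{L1}, Sacks--Uhlenbeck \cite{SU}). For the sphere this
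fails, because the energy is conformally invariant and the degree can be lost in
bubbles. The infimum of the energy in degree $d$ is attained only by holomorphic or
antiholomorphic maps. Thus it is never attained when $|d|=1$ and $g\geq1$.

The basic nonexistence result is due to Eells and Wood \cite{EW}: if $|d|\geq g$,
every solution of $(P)$ is holomorphic or antiholomorphic. In particular a torus
has no harmonic map of degree one to $S^2$. In the range $1\leq|d|\leq g-1$,
Lemaire \cite{L1,L2} constructed nonholomorphic solutions on specially chosen
surfaces with reflection symmetries. What happens in this range when the conformal
structure is \emph{prescribed} is the question left open by these papers (see
\cite{EL1,EL2} for an account). To our knowledge it has remained open even in its
first case, $g=2$ and $d=1$.

We treat hyperelliptic surfaces, a class that contains every surface of genus two.
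On such a surface the degrees of nonconstant holomorphic maps to $S^2$ are the
positive even integers and the integers greater than $g$ (see \cite{FK}). So no odd
degree in the above range has a holomorphic representative. Our main result is the
following.

\begin{thm}\label{main}
Let $\Sig$ be any hyperelliptic Riemann surface of genus $g\geq2$, and let
$1\leq|d|\leq g-1$. In each of the following cases $(P)$ has a solution which is
neither holomorphic nor antiholomorphic:
\begin{itemize}
\item[(a)] $|d|\geq\min(10,g-1)$;
\item[(b)] $|d|\leq9$ and $g\geq20$;
\item[(c)] $|d|=1$ and $g$ is even.
\end{itemize}
\end{thm}

Together with the facts just recalled, it gives complete answers.

\begin{cor}\label{cor}
On every closed Riemann surface of genus two, $(P)$ has a solution for every
$d\in\Z$. On every hyperelliptic surface of genus $g=4$ or $g\geq20$, $(P)$ has a
solution unless $g$ is odd and $|d|=g$, in which case it has none.
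\end{cor}

The solutions have a variational description, and their energy is bounded in terms
of the number $p$ of bubbles used in the proof.

\begin{thm}\label{charact}
Set $p=|d|+2$, $p=22-|d|$ and $p=g+1$ in the cases (a), (b) and (c) respectively.
The solution $u$ of Theorem \ref{main} can be chosen so that:
\begin{itemize}
\item[(i)] $4\pi|d|<\frac12\int_\Sig|\nabla u|^2<4\pi p$;
\item[(ii)] $u$ intertwines the hyperelliptic involution with the half-turn of
$S^2$ about its polar axis, and sends at least $p$ Weierstrass points to each pole;
\item[(iii)] $u$ has least energy among the Lipschitz maps of degree $d$ with
property (ii).
\end{itemize}
\end{thm}

The proof follows the scheme that Bahri and Coron \cite{BC} devised for the critical
Sobolev exponent, and that Ebobisse and Ould Ahmedou \cite{EA} carried over to the
bilaplacian (see \cite{MN} for a recent use). It sets two statements against each
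other. The first says that, if there is no solution, a certain mod $2$ class carried
by $p$ bubbles cannot be represented below the energy of $p$ bubbles. The second
comes from an expansion near the critical points at infinity: for $p$ large the
interaction of the bubbles outweighs their self-energy, and the class does fall
below that level.

Here the bubbles are pinned at the Weierstrass points, so the class is a mod $2$
zero-cycle and no higher homology is needed. There are two new difficulties. The
interaction depends on the orientations and phases of the bubbles and has no fixed
sign. We identify its optimal value with a renormalized area of a meromorphic
differential, which Jensen's formula bounds from below. Also, bubbles may split off
from harmonic maps of other degrees, and such maps always exist. We exclude this by
moving one bubble to a Weierstrass point where gluing strictly lowers the energy.
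Such a point is provided by the index formula of Eells and Wood. The use of a
symmetry goes back to Lemaire, and the strict gluing inequality to Brezis--Coron
\cite{BrC} and Jost \cite{J}.

The method needs the involution and says nothing about surfaces that are not
hyperelliptic. On hyperelliptic surfaces it leaves the solvability of $(P)$
undecided for finitely many pairs $(g,d)$, all with $3\leq g\leq19$, $d$ odd and
$|d|\leq9$.

Section 2 sets up the variational problem and describes its loss of compactness.
Section 3 contains the energy expansions. The theorems are proved in Section 4, and
two elementary lemmas are deferred to Section 5.

\section{Notation and Preliminaries}
From now on $\Sig$ is hyperelliptic of genus $g\geq2$. We denote by
$x:\Sig\to\C\cup\{\infty\}$ a holomorphic map of degree two, which we are free to
compose with a M\"obius transformation. Let $\s$ be the involution exchanging the
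sheets, and $W$ the set of its $2g+2$ fixed points, the Weierstrass points. We fix a
$\s$-invariant conformal metric. At a point of $W$ we always use a holomorphic
coordinate $z$ with $z\circ\s=-z$.

Identify $S^2$ with $\C\cup\{\infty\}$, with the metric $4\varrho(w)|dw|^2$, where
$\varrho(w)=(1+|w|^2)^{-2}$. We normalize the energy so that one bubble has energy
one:
$$
J(u):=\frac1{8\pi}\int_\Sig|\nabla u|^2
=\frac1\pi\int_\Sig\varrho(u)\bigl(|u_z|^2+|u_{\bar z}|^2\bigr).
$$
Integrals written in a coordinate are taken with respect to Lebesgue measure. For
Lipschitz maps, the integral formula for the degree gives $J(u)\geq|\deg u|$ and
\begin{equation}\label{split}
J(u)=\deg u+\frac2\pi\int_\Sig\varrho(u)\,|u_{\bar z}|^2 .
\end{equation}
Constant maps are counted as holomorphic and as antiholomorphic.

A map $u:\Sig\to S^2$ is \emph{odd} if $u\circ\s=-u$ in the coordinate $w$. A
continuous odd map sends $W$ into $\{0,\infty\}$. Its \emph{type} is
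$$
A(u):=\{a\in W:\ u(a)=\infty\}.
$$
For $A\subset W$ we define the \emph{weight} $\|A\|:=\min(|A|,\,2g+2-|A|)$ and
$$
m(A,d):=\inf\{J(u):\ u\mbox{ odd and Lipschitz},\ A(u)=A,\ \deg u=d\},
$$
with $\inf\emptyset=+\infty$. Passing from $A$ to the symmetric difference
$A\triangle\{a\}$ changes the weight by exactly one. By Lemma \ref{parity} of the
Appendix, every continuous odd map satisfies
\begin{equation}\label{par}
\deg u\equiv|A(u)|\equiv\|A(u)\|\pmod 2 .
\end{equation}

Two operations preserve oddness, energy and harmonicity. The first, $u\mapsto1/u$,
keeps the degree and replaces the type by its complement. The second,
$u\mapsto\bar u$, keeps the type and reverses the degree. Also, an odd map that is
critical for an invariant functional under odd variations is critical under all
variations, as one sees by averaging over the involution \cite{P}.

\begin{lem}\label{zeros}
Let $f$ be an odd harmonic map of degree $\delta$.
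\begin{itemize}
\item[(i)] If $f$ is holomorphic or antiholomorphic, then $J(f)\geq\|A(f)\|$.
\item[(ii)] Otherwise $\partial f$ vanishes at no more than $g-1+\delta$ points of
$W$, and $\bar\partial f$ at no more than $g-1-\delta$ points of $W$.
\end{itemize}
\end{lem}
\begin{pf}
(i) The type of a constant map has weight zero. If $f$ is not constant, then
$J(f)=|\delta|\geq|f^{-1}(\infty)|\geq|A(f)|$.

(ii) We use the index formula of \cite{EW}: if $f:\Sig\to S^2$ is harmonic and
$\partial f\not\equiv0$, then the zeros of $\partial f$ are isolated, their indices
are positive, and the sum of the indices is $2g-2+2\delta$. Near $a\in W$, in the
chart $w$ or $1/w$, the map $f$ is an odd function of $z$. Hence $f_z$ is even and
its index at $a$ is even. A zero in $W$ therefore contributes at least $2$ to the
sum. This gives the first bound, and the second follows by considering $\bar f$.
\end{pf}

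The next proposition describes how $m(A,d)$ can fail to be attained.

\begin{pro}\label{ps}
Suppose $m(A,d)<\infty$. There exist a smooth odd harmonic map $f$, possibly
constant, and integers $k_+,k_-\geq0$ such that, with $k=k_++k_-$,
$$
d=\deg f+k_+-k_-,\qquad |A\triangle A(f)|\leq k,\qquad J(f)+k\leq m(A,d).
$$
\end{pro}
\begin{pf}
For $\alpha>1$ let $E_\alpha(u)=\int_\Sig(1+|\nabla u|^2)^\alpha$. The embedding
$W^{1,2\alpha}\subset C^0$ is compact, and type and degree are locally constant in
the $C^0$ topology. So $E_\alpha$ has a minimizer $u_\alpha$ among the odd
$W^{1,2\alpha}$ maps of type $A$ and degree $d$, and $u_\alpha$ is a critical point
of $E_\alpha$. For every Lipschitz competitor $v$,
$$
|\Sig|+8\pi J(u_\alpha)\leq E_\alpha(u_\alpha)\leq E_\alpha(v)
\longrightarrow|\Sig|+8\pi J(v)\qquad(\alpha\to1).
$$
Thus $\limsup J(u_\alpha)\leq m(A,d)$.

By \cite{SU}, critical points of $E_\alpha$ with $\alpha\to1$ and $E_\alpha$ bounded
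have a subsequence $u_i$ converging in $C^1_{loc}(\Sig\setminus S)$, with $S$ finite,
to a smooth harmonic map $f:\Sig\to S^2$. Here $f$ is odd, and we may assume
$W\subset S$.

For $a\in S$ let $D_r(a)=\{|z|<r\}$ be a small coordinate disc. Take a chart of
$S^2$ centred at $f(a)$, namely $w$ or $1/w$ if $a\in W$. For $i\geq i(r)$ we have
$|u_i|\leq Cr$ and $|\nabla u_i|\leq C$ on $\partial D_r(a)$ in this chart. Define
$v_a:\C\cup\{\infty\}\to S^2$ by
$$
v_a(z)=
\begin{cases}
u_i(z)&\mbox{if } |z|\leq r,\\
(2-|z|/r)\,u_i(rz/|z|)&\mbox{if } r\leq|z|\leq2r,\\
f(a)&\mbox{if } |z|\geq2r,
\end{cases}
$$
and put $\ell_a=\deg v_a$. The annulus contributes $O(r^2)$ to the energy and to the
degree integral of $v_a$. Since $J(v_a)\geq|\ell_a|$, we obtain
$$
d=\deg f+\sum_{a\in S}\ell_a+O(r^2)+o(1),\qquad
J(u_i)\geq J(f)+\sum_{a\in S}|\ell_a|-Cr^2-o(1),
$$
where $o(1)\to0$ as $i\to\infty$ with $r$ fixed. If $a\in A\triangle A(f)$, then
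$v_a$ is odd and exactly one of $v_a(0)$, $v_a(\infty)$ equals $\infty$. By Lemma
\ref{parity}, $\ell_a$ is then an odd integer, so $\ell_a\neq0$.

Now let $r\to0$ and let $i\to\infty$ fast enough. The integers $\ell_a$ are bounded,
hence constant along a subsequence. The numbers
$k_\pm=\sum_a\max(\pm\ell_a,0)$ have the required properties.
\end{pf}

\section{Expansion of the energy near its critical points at infinity}

We begin with the cost of one bubble. Part (ii) below is an equivariant form of the
gluing inequality of \cite{BrC,J}.

\begin{lem}\label{glue}
Let $a\in W$.
\begin{itemize}
\item[(i)] For all $A$ and $d$, we have $m(A\triangle\{a\},d\pm1)\leq m(A,d)+1$.
\item[(ii)] Let $f$ be an odd harmonic map of type $A$ and degree $\delta$. If
$\bar\partial f(a)\neq0$, then $m(A\triangle\{a\},\delta+1)<J(f)+1$. If
$\partial f(a)\neq0$, then $m(A\triangle\{a\},\delta-1)<J(f)+1$.
\end{itemize}
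\end{lem}
\begin{pf}
By conjugation it suffices to prove the statements in which the degree increases.
Let $u$ be odd and Lipschitz. Replacing $u$ by $1/u$ if necessary, assume $u(a)=0$.
Choose a coordinate disc $D$ about $a$ on which $|u|\leq1$, and a radial function
$\chi\in C_c^\infty(D)$ equal to $1$ near $a$. For $c\in\C\setminus\{0\}$ and $t>0$
set
$$
V=\frac{c\chi}z,\qquad u_t=u+tV\ \mbox{ in }D,\qquad u_t=u\ \mbox{ outside }D.
$$
Near $a$ we have $1/u_t=z/(tc+zu)$. So $u_t$ is an odd Lipschitz map into $S^2$, and
in $D$ it takes the value $\infty$ only at $a$, with local degree one. Its type is
$A(u)\triangle\{a\}$ and its degree is $\deg u+1$. By (\ref{split}),
$$
J(u_t)=J(u)+1+\frac2\pi\bigl(I(t)-I(0)\bigr),\qquad
I(t):=\int_D\varrho(u+tV)\,|u_{\bar z}+tV_{\bar z}|^2 ,
$$
where $V_{\bar z}=c\chi_{\bar z}/z$ is the pointwise derivative. The functions
$\varrho$, $\nabla\varrho$, $u_{\bar z}$ and $V_{\bar z}$ are bounded. Hence, for
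$|t|\leq1$, the $t$-derivative of the integrand is bounded by the integrable function
$C/|z|$, and $I$ is differentiable at $0$. Letting $t\to0$ proves (i).

If $u=f$ is harmonic, it satisfies
$\partial_{\bar z}\bigl(\varrho(f)\ov{f_{\bar z}}\bigr)=\varrho_w(f)|f_{\bar z}|^2$,
the Euler--Lagrange equation of (\ref{split}). By Stokes' formula on $D\setminus\{0\}$,
\begin{align*}
I'(0)&=2\,\mathrm{Re}\int_D\Bigl(\varrho(f)\ov{f_{\bar z}}\,V_{\bar z}
+\varrho_w(f)|f_{\bar z}|^2V\Bigr)\\
&=2\,\mathrm{Re}\int_{D\setminus\{0\}}
\partial_{\bar z}\bigl(\varrho(f)\ov{f_{\bar z}}\,V\bigr)
=-2\pi\,\mathrm{Re}\bigl(c\,\ov{f_{\bar z}(0)}\bigr).
\end{align*}
This is negative for $c=f_{\bar z}(0)$, which proves (ii).
\end{pf}

We now place one bubble of degree $-1$ at a point $b\in W$, and $n$ bubbles of degree
$+1$ at distinct points $a_1,\dots,a_n\in W\setminus\{b\}$, where $0\leq n\leq g$. Fix
a coordinate $z$ at $b$. Let $\cF$ be the affine space of meromorphic differentials
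$\eta$ on $\Sig$ such that
\begin{itemize}
\item $\s^*\eta=-\eta$ and $\eta$ is holomorphic off $b$;
\item $\eta=(z^{-2}+O(1))\,dz$ at $b$;
\item $\eta$ vanishes at $a_1,\dots,a_n$.
\end{itemize}
This space is not empty; its elements are written out in (\ref{eta}) below. Every
holomorphic differential satisfies $\s^*\omega=-\omega$. So the vector space
underlying $\cF$ consists of all the holomorphic differentials vanishing at
$a_1,\dots,a_n$.

With $|\eta|^2=\frac i2\eta\wedge\bar\eta$, define the \emph{renormalized area}
$$
\cA(\eta):=\lim_{r\to0}\Bigl(\int_{\Sig\setminus\{|z|<r\}}|\eta|^2-\frac\pi{r^2}\Bigr).
$$
The limit exists because distinct powers of $z$ are orthogonal on circles. For $\omega$
holomorphic,
\begin{equation}\label{quad}
\cA(\eta+\omega)=\cA(\eta)
+2\,\mathrm{Re}\Bigl(\mathrm{p.v.}\int_\Sig\tfrac i2\,\omega\wedge\bar\eta\Bigr)
+\int_\Sig|\omega|^2 .
\end{equation}
Hence $\cA$ attains its minimum on $\cF$. We denote this minimum by
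$\Lambda=\Lambda(b;a_1,\dots,a_n)$.

\begin{pro}\label{expansion}
Let $A=\{b,a_1,\dots,a_n\}$. As $\e\to0$,
$$
m(A,n-1)\leq n+1-\frac2\pi\,\Lambda\,\e^2+o(\e^2).
$$
In particular, if $\Lambda>0$ then $m(A,n-1)<n+1$.
\end{pro}
\begin{pf}
Let $\eta\in\cF$ be the minimizer. Near $b$ it has an odd primitive, which we write as
$-1/\zeta$. Then $\zeta=z+\gamma z^3+\cdots$ is an odd coordinate and
$\eta=d\zeta/\zeta^2$. In polar coordinates for $\zeta$, the circle $|z|=r$ has the
equation $|\zeta|=r\bigl(1+r^2\,\mathrm{Re}(\gamma \ee^{2i\theta})+O(r^4)\bigr)$. So the
signed integral of $|\zeta|^{-4}$ between $\{|z|=r\}$ and $\{|\zeta|=r\}$ is $O(r^2)$,
and $\cA(\eta)$ may be computed with $\zeta$ in place of $z$. Since
$\eta=d\zeta/\zeta^2$ exactly, for all small $r$ we get
\begin{equation}\label{outer}
\int_{\Sig\setminus\{|\zeta|<r\}}|\eta|^2=\frac\pi{r^2}+\Lambda .
\end{equation}

\smallskip
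\noindent\emph{Step 1: the test map.}
Let $\chi$ be a radial cut-off in the coordinate $\zeta$, equal to $1$ near $b$. The
$(0,1)$-form $\beta=\bar\eta+\bar\partial(\chi/\bar\zeta)$ on $\Sig\setminus\{b\}$
vanishes near $b$, so it is smooth on $\Sig$. Let $\omega$ be a holomorphic
differential vanishing at $a_1,\dots,a_n$. By (\ref{quad}) and minimality,
$\mathrm{p.v.}\int\omega\wedge\bar\eta=0$. Moreover
$$
\oint_{|\zeta|=r}\frac\omega{\bar\zeta}=\frac1{r^2}\oint_{|\zeta|=r}\zeta\,\omega=0 .
$$
Stokes' formula therefore gives $\int_\Sig\omega\wedge\beta=0$.

By Serre duality, this orthogonality is the condition for solving
$\bar\partial h_1=\beta$ with $h_1$ a smooth section of the line bundle
$\mathcal O(a_1+\dots+a_n)$. Near $a_j$, the function $h_1$ differs from a smooth local
solution by a meromorphic function with at most a simple pole. Let $h$ be the odd part of
$h_1-\chi/\bar\zeta$. Then $h$ is smooth on $\Sig\setminus A$, it satisfies
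$\bar\partial h=\bar\eta$ there, and
$$
h=\frac{c_j}z+\mbox{smooth}\quad\mbox{near }a_j,\qquad
h=-\frac1{\bar\zeta}+\varphi(\zeta)\quad\mbox{near }b,
$$
where $c_j\in\C$ and $\varphi(\zeta)=\kappa\zeta+O(\zeta^3)$ is holomorphic.

The differential $\eta$ vanishes at the $a_j$, so $h\eta$ is bounded near these points.
Applying Stokes' formula to $\eta\wedge\bar\eta=-d(h\eta)$, we find
$$
\int_{\Sig\setminus\{|\zeta|<r\}}|\eta|^2
=\frac i2\oint_{|\zeta|=r}\Bigl(-\frac\zeta{r^2}+\varphi\Bigr)\frac{d\zeta}{\zeta^2}
=\frac\pi{r^2}-\pi\kappa .
$$
Comparison with (\ref{outer}) shows that $\kappa$ is real and
\begin{equation}\label{kappa}
\pi\kappa=-\Lambda .
\end{equation}

Set $u_\e=\e h$. This is a smooth odd map into $S^2$, of type
$\{b\}\cup\{a_j:c_j\neq0\}$. Let $n'$ be the number of nonzero $c_j$. Counting the
preimages of $\infty$ with their signs gives $\deg u_\e=n'-1$.

\smallskip
\noindent\emph{Step 2: the expansion.}
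By (\ref{split}),
$$
J(u_\e)=n'-1+\frac2\pi\,T_\e,\qquad
T_\e:=\int_\Sig\frac{\e^2|\eta|^2}{(1+\e^2|h|^2)^2}.
$$
Fix a small $r$. By (\ref{outer}), the complement of $\{|\zeta|<r\}$ contributes at most
$\e^2(\pi r^{-2}+\Lambda)$ to $T_\e$. In the disc,
$$
|\zeta h|^2=|1-\bar\zeta\varphi|^2\geq1-(2\kappa+Cr^2)|\zeta|^2 ,
$$
with $C$ independent of $r$. Put $\lambda=1-(2\kappa+Cr^2)\e^2$. The disc contributes
\begin{align*}
\int_{|\zeta|<r}\frac{\e^2}{(|\zeta|^2+\e^2|\zeta h|^2)^2}
&\leq\int_{|\zeta|<r}\frac{\e^2}{(\e^2+\lambda|\zeta|^2)^2}
=\frac{\pi r^2}{\e^2+\lambda r^2}\\
&=\pi+\pi\bigl(2\kappa+Cr^2-r^{-2}\bigr)\e^2+O_r(\e^4).
\end{align*}
Adding the two contributions and using (\ref{kappa}),
$$
T_\e\leq\pi-(\Lambda-C\pi r^2)\,\e^2+O_r(\e^4).
$$
Since $r$ is arbitrary, $J(u_\e)\leq n'+1-\frac2\pi\Lambda\e^2+o(\e^2)$. Finally, Lemma
\ref{glue} (i) allows us to add a bubble of degree $+1$ at each of the $n-n'$ points
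$a_j$ with $c_j=0$.
\end{pf}

\begin{rem}
{\rm For $n=0$ the number $-\Lambda$ is the self-energy of a single bubble. It plays the
part of the regular part of the Green function in \cite{BC,EA}; compare the one-bubble
expansion in \cite{R}, and \cite{CM} for the $H$-system. Each further bubble imposes one
linear condition on $\cF$, and so can only increase $\Lambda$.}
\end{rem}

The next proposition shows that eleven bubbles always overcome the self-energy,
regardless of the genus and of the conformal structure.

\begin{pro}\label{many}
If $\min(11,g)\leq n\leq g$, there are distinct points $b,a_1,\dots,a_n\in W$ such that
$\Lambda(b;a_1,\dots,a_n)>0$.
\end{pro}
\begin{pf}
Normalize $x$ so that $\infty$ is a branch value. Among the $2g+1$ finite branch values
choose two at least distance, and move them to $0$ and $1$ by an affine map. The finite
branch values are now $0,x_1,\dots,x_{2g}$, and their mutual distances are at least $1$.
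We order them so that $s_j=|x_j|$ satisfies $1=s_1\leq s_2\leq\dots\leq s_{2g}$. Let $b$
be the point over $0$ and $a_j$ the point over $x_j$.

Write $\Sig$ as $y^2=x\prod_{j=1}^{2g}(1-x/x_j)$. At $b$ take the coordinate $z$ with
$x=z^2$ and $y/z\to1$. The holomorphic differentials are spanned by $x^k\,dx/y$,
$0\leq k\leq g-1$. Hence the elements of $\cF$ are
\begin{equation}\label{eta}
\eta=\frac{Q(x)\,dx}{2xy},\qquad \deg Q\leq g,\quad Q(0)=1,\quad
Q(x_1)=\dots=Q(x_n)=0,
\end{equation}
with $Q$ a polynomial. Let $M(s)$ be the mean of $|F|$ on the circle $|x|=s$, where
$F=Q^2/\prod_{j=1}^{2g}(1-x/x_j)$. Since $x$ has degree two,
$$
\int_{\Sig\setminus\{|z|<r\}}|\eta|^2=\frac12\int_{|x|>r^2}\frac{|F|}{|x|^3}
=\pi\int_{r^2}^\infty\frac{M(s)}{s^2}\,ds .
$$
It follows that
$$
\cA(\eta)=\pi\int_0^\infty\frac{M(s)-1}{s^2}\,ds .
$$

The number $\log M(s)$ is at least the mean of $\log|F|$. By Jensen's formula, discarding
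the nonnegative contribution of the other zeros of $Q$, we get
$$
M(s)\geq\Phi(s):=
\frac{\prod_{j\leq n}\max(1,s/s_j)}{\prod_{j>n}\max(1,s/s_j)} .
$$
In $|x|<1$ the function $F$ is holomorphic with $F(0)=1$. It is not constant, because it
has odd order at $x_1$. So $M(s)>1=\Phi(s)$ for $0<s<1$, and
$$
\cA(\eta)>\pi\Bigl(\int_1^\infty\frac{\Phi(s)}{s^2}\,ds-1\Bigr).
$$
As the minimum $\Lambda$ is attained, it remains to prove
\begin{equation}\label{goal}
\int_1^\infty\frac{\Phi(s)}{s^2}\,ds\geq1 .
\end{equation}

If $n=g$, then $\Phi\geq1$ because $s_j\leq s_{j+g}$, and (\ref{goal}) follows.

Let $n\geq11$ and put $\rho=s_3$. On $[1,\rho]$ we have $\Phi(s)\geq s$, so this interval
contributes at least $\log\rho$. This suffices if $\rho\geq\ee$. Otherwise put
$\tau=(3-2\log\rho)^{1/2}>1$. By Lemma \ref{packing}, at most $17$ of the $x_j$ lie in
$\{\rho\leq|x|\leq\tau\rho\}$. Hence $s_j>\tau\rho$ for $j\geq20$.

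For $s\leq\tau\rho$, the factors of the denominator of $\Phi$ that differ from $1$ thus
have indices in $\{12,\dots,19\}$. Each is bounded by the factor of index $j-8$ in the
numerator. The first three factors of the numerator are left over, and they give
$\Phi(s)\geq s^3/\rho^2$ on $[\rho,\tau\rho]$. Therefore
$$
\int_1^\infty\frac{\Phi(s)}{s^2}\,ds\geq\log\rho+\frac{\tau^2-1}2=1 .
$$
\end{pf}

To reach degree one in every even genus we use $g+1$ bubbles, about half of each
orientation. In this case the interaction can be computed exactly after integration over
the concentration parameter.

\begin{pro}\label{green}
If $g$ is even, there is a set $A\subset W$ with $|A|=g+1$ and $m(A,1)<g+1$.
\end{pro}
\begin{pf}
This time take all the branch values $x_1,\dots,x_{2g+2}$ finite, and write $\Sig$ as
$y^2=\prod_j(x-x_j)$. Call $\nu\in\{\pm1\}^{2g+2}$ \emph{neutral} if $\sum\nu_j=0$. For
neutral $\nu$ set
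$$
h_\nu=\frac1y\prod_{\nu_j=1}(x-x_j),\qquad
v_\nu=\log|h_\nu|=\frac12\sum_j\nu_j\log|x-x_j| .
$$
The function $h_\nu$ is odd and meromorphic of degree $g+1$. Over $x_j$ it has a simple
zero if $\nu_j=1$ and a simple pole if $\nu_j=-1$.

Choose a neutral $\nu$ which maximizes the interaction
$$
\Psi(\nu):=\sum_{i\neq j}\nu_i\nu_j\log\frac1{|x_i-x_j|}.
$$
Since $g+1$ is odd, there is a neutral $\nu'$ with $\sum_{\nu_j=1}\nu'_j=1$. Consider the
maps
$$
u_t=\ee^t\,|h_\nu|\,\frac{h_{\nu'}}{|h_{\nu'}|},\qquad t\in\R .
$$
Near a point of $W$, the map $u_t$ is the product of $z^{\pm1}$ or $\bar z^{\pm1}$ with a
smooth nonvanishing function. So $u_t$ is smooth and odd. Its type $A$ consists of the
$g+1$ points with $\nu_j=-1$. Counting its zeros with their signs gives $\deg u_t=1$.

If $u=\ee^{v+i\phi}$, then
$|\nabla u|^2=(|\nabla v|^2+|\nabla\phi|^2)/\cosh^2v$. For $u_t$ we have $v=v_\nu+t$ and
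$|\nabla\phi|=|\nabla v_{\nu'}|$. Subtracting $J(\ee^th_\nu)=g+1$, we obtain
$$
J(u_t)-(g+1)=\frac1{8\pi}\int_\Sig
\frac{|\nabla v_{\nu'}|^2-|\nabla v_\nu|^2}{\cosh^2(v_\nu+t)} .
$$
The numerator equals $\nabla(v_{\nu'}+v_\nu)\cdot\nabla(v_{\nu'}-v_\nu)$. The two factors
have no common singularity, so it is integrable. By Green's formula its integral over
$\Sig$ is $\pi\bigl(\Psi(\nu')-\Psi(\nu)\bigr)$. Fubini's theorem now yields
$$
\int_\R\bigl(J(u_t)-(g+1)\bigr)\,dt=\frac14\bigl(\Psi(\nu')-\Psi(\nu)\bigr)\leq0 .
$$
Thus $J(u_t)\leq g+1$ for some $t$.

If $m(A,1)$ were equal to $g+1$, this $u_t$ would be a minimizer, hence harmonic. On
$\Sig\setminus W$ it would satisfy
$$
\Delta v=(|\nabla v|^2-|\nabla\phi|^2)\tanh v .
$$
As $v_\nu$ is harmonic and nonconstant there, this forces
$|\nabla v_\nu|\equiv|\nabla v_{\nu'}|$. The rational functions $\sum\nu_j/(x-x_j)$ and
$\sum\nu'_j/(x-x_j)$ then have the same modulus. They are therefore proportional, and
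$\nu'=\pm\nu$. This contradicts $\sum_{\nu_j=1}\nu'_j=1$.
\end{pf}

\section{Proof of Theorem \ref{main}}

By conjugation we may assume $1\leq d\leq g-1$. For an integer $p$ let
$$
\mu_p:=\min\{m(A,d):\ A\subset W,\ \|A\|\geq p\}.
$$
This is the infimum of $J$ over the odd Lipschitz maps of degree $d$ that send at least
$p$ Weierstrass points to each pole. We say that $p$ is \emph{admissible} if
$p\equiv d\pmod2$, $d+2\leq p\leq g+1$, and
\begin{equation}\label{adm}
p=d+2\qquad\mbox{or}\qquad p+d\leq g+2 .
\end{equation}
The estimates of Section 3 give the following.

\begin{pro}\label{below}
In each case of Theorem \ref{main}, the integer $p$ of Theorem \ref{charact} is admissible
and $\mu_p<p$.
\end{pro}
\begin{pf}
Admissibility follows at once from the values of $p$.

In case (a), apply Propositions \ref{many} and \ref{expansion} with $n=d+1$. They give a
set $A$ of $d+2$ points with $m(A,d)<d+2$.

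In case (b), the same propositions with $n=11$ give a set $A_0$ of $12$ points with
$m(A_0,10)<12$. Using Lemma \ref{glue} (i), add bubbles of degree $-1$ at $10-d$ points of
$W\setminus A_0$. We obtain a set $A$ of $22-d$ points with $m(A,d)<22-d$.

Case (c) is Proposition \ref{green}. In all three cases $|A|=p\leq g+1$, so $\|A\|=p$.
\end{pf}

The absence of solutions forces the opposite inequality.

\begin{pro}\label{above}
Let $p$ be admissible. If $\mu_p$ is not attained by a harmonic map, and in particular if
$(P)$ has no solution, then $\mu_p\geq p$.
\end{pro}
\begin{pf}
Suppose that $\mu_p<p$. Choose $A$ with $\|A\|\geq p$ and $m(A,d)=\mu_p$, and let $f$,
$k_\pm$, $k$ be given by Proposition \ref{ps}. If $k=0$, then $f$ attains $\mu_p$, which is
excluded. So $k\geq1$.

Put $\delta=\deg f$, $B=A(f)$ and $q=\|B\|$. Replacing $f$ by $1/f$ and $A$ by its
complement if necessary, we may assume $|B|=q$. Proposition \ref{ps} and (\ref{par}) give
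\begin{equation}\label{body}
0\leq J(f)\leq\mu_p-k<p-k\leq q,\qquad q\equiv\delta\equiv p-k\pmod2 .
\end{equation}
By Lemma \ref{zeros} (i), $f$ is neither holomorphic nor antiholomorphic. We shall attach
the $k$ bubbles to $f$ again, at other points, with a strict gain of energy.

\smallskip
\noindent\emph{Step 1: the points available for the first bubble.}
Let
$$
W':=\{a\in W:\ \|B\triangle\{a\}\|\geq p-k+1\}.
$$
If $q>p-k$, then $q\geq p-k+2$ by parity, and $W'=W$. If $q=p-k$, then $q\leq g$, and $W'$
contains $W\setminus B$. In both cases
\begin{equation}\label{room}
|W'|\geq2g+2-p+k .
\end{equation}

\smallskip
\noindent\emph{Step 2: one of these points gives a strict gain.}
Assume first that $k_+\geq1$. Since $\delta\geq d-k$, Lemma \ref{zeros} (ii) shows that
$\bar\partial f$ vanishes at no more than $g-1-d+k$ points of $W$. On the other hand
$|W'|\geq g+1+k$, by (\ref{room}) and $p\leq g+1$. So $\bar\partial f(a)\neq0$ for some
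$a\in W'$. We attach a bubble of degree $+1$ at $a$.

Assume next that $k_+=0$, so that $\delta=d+k$. Then (\ref{body}) gives
$d+k\leq J(f)<p-k$, whence $p>d+2$. By (\ref{adm}), $p+d\leq g+2$, and (\ref{room}) gives
$|W'|\geq g+d+k$. But $\partial f$ vanishes at no more than $g-1+d+k$ points of $W$. So
$\partial f(a)\neq0$ for some $a\in W'$. We attach a bubble of degree $-1$ at $a$.

In either case we have used one of the $k$ bubbles. With $B_1=B\triangle\{a\}$, Lemma
\ref{glue} (ii) gives
$$
m(B_1,\delta\pm1)<J(f)+1,\qquad\|B_1\|\geq p-k+1 ,
$$
the sign being that of the attached bubble.

\smallskip
\noindent\emph{Step 3: the remaining bubbles.}
Attach the other $k-1$ bubbles one at a time, by Lemma \ref{glue} (i). Whenever the current
weight is less than $g+1$, choose the point so that the weight increases. When the weight
equals $g+1$, choose any point; the weight then becomes $g$.

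The final degree is $\delta+k_+-k_-=d$. The final type $B_k$ satisfies
$\|B_k\|\geq\min(p,g)\geq p-1$ and $\|B_k\|\equiv q+k\equiv p\pmod2$. Hence
$\|B_k\|\geq p$, and
$$
\mu_p\leq m(B_k,d)<J(f)+k\leq\mu_p ,
$$
which is absurd.
\end{pf}

\noindent{\bf End of the proof of Theorems \ref{main} and \ref{charact}.}
By Propositions \ref{below} and \ref{above}, $\mu_p$ is attained by an odd harmonic map $u$
of degree $d$, and $J(u)<p\leq\|A(u)\|$. Lemma \ref{zeros} (i) shows that $u$ is neither
holomorphic nor antiholomorphic. By (\ref{split}) it follows that $J(u)>d$. Since
$\frac12\int|\nabla u|^2=4\pi J(u)$, both theorems are proved.
\hfill\rule{2mm}{2mm}

\begin{rem}
{\rm For $d=g-1$ the index formula shows that $\bar\partial u$ has no zeros. By Kenmotsu's
representation \cite{K}, $u$ is then, up to orientation, the Gauss map of a conformal
immersion of the universal cover of $\Sig$ into $\R^3$ with constant nonzero mean curvature.
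This immersion has no branch points, and the deck transformations act on it by translations.
By case (a), such an immersion exists for every hyperelliptic surface.}
\end{rem}

\section{Appendix}

\begin{lem}\label{parity}
Let $(M,\s)$ be either $\Sig$ with its hyperelliptic involution, or $\C\cup\{\infty\}$ with
$\s(z)=-z$. Let $u:M\to S^2$ be continuous with $u\circ\s=-u$. Then $\deg u$ is congruent
modulo $2$ to the number of fixed points of $\s$ at which $u=\infty$.
\end{lem}
\begin{pf}
A small odd perturbation changes neither number, so we may assume that $u$ is smooth. Near a
fixed point where $u=\infty$, add to $1/u$ a function $t\chi(|z|)z$, with $\chi$ a cut-off
and $t$ small, chosen so that the differential at the fixed point becomes invertible. Away
from the fixed points $\s$ acts freely. The transversality theorem, applied on the quotient,
then gives a further odd perturbation for which $\infty$ is a regular value. The points of
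$u^{-1}(\infty)$ that are not fixed are exchanged in pairs by $\s$, and the lemma follows.
\end{pf}

\begin{lem}\label{packing}
Let $1\leq\rho<\ee$ and $\tau=(3-2\log\rho)^{1/2}$. A subset of the annulus
$\{x\in\C:\rho\leq|x|\leq\tau\rho\}$ whose mutual distances are at least $1$ has at most
$17$ points.
\end{lem}
\begin{pf}
Among $18$ points, two have arguments differing by at most $\pi/9$. Let $s$ and $s'$ be
their moduli. Since $2-2\cos(\pi/9)\leq(\pi/9)^2<1/8$, the square of their distance is at
most $(s-s')^2+ss'/8$. This quadratic form is convex. It is therefore enough to show that it
is less than $1$ at the corners of the square $[\rho,\tau\rho]^2$.

We have $\rho^2=\ee^{3-\tau^2}$. At the two corners on the diagonal, the form is at most
$\tau^2\ee^{3-\tau^2}/8\leq\ee^2/8<1$. At the other two corners, writing $\tau=1+t$ with
$t>0$, the required inequality is
$$
\ee^2\Bigl(t^2+\frac{1+t}8\Bigr)<\ee^{2t+t^2}.
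$$
Now $\ee^2<7.4$ and $\ee^{2t+t^2}\geq1+2t+3t^2+\frac{10}3t^3+\frac{19}6t^4$. So the right
side exceeds the left side by at least
$$
\Bigl(0.075+\frac{19}6t^4\Bigr)+\Bigl(1.075\,t+\frac{10}3t^3\Bigr)-4.4\,t^2
\geq(0.9+3.7-4.4)\,t^2>0 ,
$$
where the arithmetic--geometric mean inequality was applied to each bracket.
\end{pf}

\end{document}
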